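\documentclass[oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem*{Def-intro}{Definition}
\newtheorem{Rk}[Def]{Remark}
\newtheorem{Exl}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Th}[Def]{Theorem}
\newtheorem*{Th-intro}{Theorem}
\newtheorem*{Conj-intro}{Conjecture}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cr}[Def]{Corollary}
\newtheorem{Lm}[Def]{Lemma}

\begin{document}

\title[Chern numbers and fixed points of unitary circle manifolds]
{Divisibility of Chern numbers and\\ fixed points of unitary circle manifolds}
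\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kosniowski conjectured that a unitary circle manifold with isolated fixed points
which does not bound equivariantly has a number of fixed points at least linear
in its dimension. We prove such a bound for unitary manifolds that are not
boundaries of smooth manifolds, in particular whenever the number of fixed
points is odd. We also prove it for unitary manifolds with non-zero
$\chi_y$-genus, and for those having a non-zero Chern number of at most
exponential size.

These results follow from a divisibility theorem which allows arbitrary fixed
sets. If $M$ has dimension $2n$ and the even Betti numbers of its fixed set add
up to $b$, then the greatest common divisor of the Chern numbers of $M$ is
either zero or at least $(n/225b)^n$.

We do not prove the conjecture in full. We show that the remaining case
contains a finiteness problem for the Prouhet--Tarry--Escott equations.
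\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Unitary circle manifolds}

A unitary $S^1$-manifold is a closed smooth manifold $M$ with a circle action
and an invariant complex structure on $TM\oplus\RR^{2r}$, where the action on
$\RR^{2r}$ is trivial. Let $\dim M=2n>0$. An isolated fixed point $x$ carries a
multiset $w_x$ of $n$ non-zero integers, its weights. It also carries a sign
$\varepsilon_x$, which compares the orientation of $M$ with the complex
orientation of $T_xM$. These data determine all Chern numbers of $M$.

The signs are the characteristic feature of the unitary setting. They are all
positive for an almost complex manifold, but in general their sum may vanish.
For instance, a sphere of any even dimension has a unitary circle action with
two fixed points of opposite signs. This sphere bounds an invariant disc, and
one expects that large manifolds with few fixed points always bound.

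\subsection*{Kosniowski's conjecture}

The following was proposed in 1979.

\begin{Conj-intro}[Kosniowski \cite{Kos}]
If a unitary $S^1$-manifold $M$ with isolated fixed points does not bound
equivariantly, then the number of its fixed points is bounded from below by an
increasing linear function of $\dim M$, independent of $M$.
\end{Conj-intro}

Kosniowski treated two fixed points, and Jang \cite{Jang} treated almost complex
manifolds with three. Linear bounds are known under additional hypotheses of two
kinds. The first is a larger symmetry group: L\"u and Tan \cite{LuTan} proved
the bound $\lceil n/2\rceil+1$ for effective actions of a torus of rank $n$.
The second is the non-vanishing of a Chern number with many factors. Thus
$c_1^n\ne0$ forces $n+1$ fixed points (Hattori \cite{Hat85}), and Li and Liu
\cite{LiLiu} obtained similar bounds from powers of other monomials. Arguments
of the second kind count the factors of a monomial. They give little
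information when the only non-zero Chern numbers are products of a few classes
of high degree. Our aim is to treat these products.

\subsection*{Results of the paper}

\subsubsection*{Divisibility of Chern numbers}

Equivariant Chern numbers are integers attached to the monomials in Chern
classes of degree at least $n$. In degree $n$ they are the ordinary Chern
numbers. They all vanish exactly when $M$ bounds equivariantly
(\cite[Appendix H]{GGK}, \cite{LuWang}).

\begin{Def-intro}
Let $M$ be a unitary $S^1$-manifold which does not bound equivariantly. Denote
by $D\ge n$ the least degree of a non-zero equivariant Chern number, and by
$\delta\ge1$ the greatest common divisor of the equivariant Chern numbers of
degree $D$. Denote by $b$ the sum of the even rational Betti numbers of the
fixed set.
\end{Def-intro}

If the fixed points are isolated, then $b$ is their number. Our main theorem
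makes no assumption on the fixed set.

\begin{Th-intro}[Theorem \ref{th:main}]
For every prime $p$ we have $v_p(\delta)\ge D/p-8(b-1)$. Moreover,
$$ n\ \le\ D\ \le\ 225\,(b-1)\,\delta^{1/D}. $$
\end{Th-intro}

In this generality the factor $\delta^{1/D}$ cannot be removed, and its exponent
cannot be lowered by a constant factor (Example \ref{ex:sphere}).

\subsubsection*{Linear bounds}

To obtain a linear bound it suffices to find one Chern number which is not too
divisible.

\begin{Th-intro}[Corollaries \ref{cr:odd}, \ref{cr:small}, \ref{cr:chi}]
Let $M$ be a unitary $S^1$-manifold of dimension $2n>0$ whose fixed set consists
of $k$ points.
\begin{enumerate}[i)]
\item If $M$ is not the boundary of a compact smooth manifold, then
$k\ge1+3n/40$. This applies whenever $k$ is odd.
\item If some Chern number of $M$ is not divisible by $p^{\nu+1}$, then
$k\ge 1+(n/p-\nu)/8$.
\item If some Chern number $c$ of $M$ satisfies $0<|c|\le B^n$, then
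$k\ge1+n/(225B)$.
\item If $\chi_y(M)\neq0$, for example if the signature or the Todd genus is
non-zero, then $k\ge1+n/34$.
\end{enumerate}
\end{Th-intro}

Statements i)--iii) hold for arbitrary fixed sets, with $b$ in place of $k$.

\subsubsection*{What is not proved}

These results fall short of the full conjecture. They show that along any
sequence of equivariantly non-bounding manifolds with $k/n\to0$, the
$\chi_y$-genus is eventually zero and $\delta^{1/D}$ tends to infinity. We cannot
exclude such sequences. In Appendix \ref{app} we show that excluding them
requires a non-existence theorem for certain nearly ideal solutions of the
Prouhet--Tarry--Escott problem.

\subsubsection*{Methods and ideas of the proof}

The Chern classes of $M$ modulo numerical equivalence form a graded ring $P$ with
top degree $D$. The localization theorem gives $\dim P\le b$. Hence, if $b$ is
small, then $P$ vanishes in most degrees.

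The Chern character maps K-theory to a subring of $P$ which is stable under the
Adams operations. The component of degree $i$ of the Chern character has
denominator $i!$. When most degrees are absent, this component can be isolated
by a polynomial of low degree in a single Adams operation. The cost of doing so
is much smaller than $i!$, and the difference appears as divisibility of Chern
numbers. This use of the eigenvalues of an Adams operation is due to Adams and
Atiyah \cite{AA}, see also \cite{At}. When only two degrees are present it
reduces to Bott's integrality theorem for spheres.

The additional point is a relative form of the argument
(Lemma \ref{lm:step}). The cost of passing from degree $a$ to degree $a+i$
depends only on the degrees present between $a$ and $a+i$. For the successive
factors of a monomial these intervals are disjoint, so that the total cost is
linear in $b$.

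\subsubsection*{Outline of the paper}

Section \ref{sec:prelim} fixes the notation and states the classical results
that we use. Section \ref{sec:ring} introduces the ring $P$ and proves the
relative lemma. Section \ref{sec:proof} proves the main theorem, and
Section \ref{sec:appl} deduces the linear bounds. Appendix \ref{app} relates the
remaining case to the Prouhet--Tarry--Escott problem.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a unitary $S^1$-manifold of dimension $2n>0$ with fixed set
$F$, and $b=\dim_\QQ H^{\mathrm{ev}}(F;\QQ)$. We write $T\in K_{S^1}(M)$ for the
stable tangent bundle, normalized to have rank $n$, and $v_p$ for the $p$-adic
valuation.

\subsection{Characteristic classes and Adams operations}

Let $\Lambda=\QQ[c_1,c_2,\ldots]$, where $\deg c_i=i$, and let $\hat\Lambda$ be
its completion. The component of degree $j$ of an element $f$ is denoted by
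$f_j$. Let $N_i\in\Lambda$ be the sum of the $i$-th powers of the Chern roots.
We have
$$ 1+c_1+c_2+\cdots=\exp\Big(\sum_{i\ge1}(-1)^{i-1}N_i/i\Big). $$
Since $\ell_1!\cdots\ell_m!$ divides $(\ell_1+\cdots+\ell_m)!$, expanding the
exponential gives the following.

\begin{Lm}\label{lm:newton}
Every monomial of degree $D$ in the classes $c_i$ is a $\ZZ$-linear combination
of the elements
$$ \frac{N_{i_1}\cdots N_{i_\ell}}{\ell!\; i_1\cdots i_\ell},
\qquad i_1+\cdots+i_\ell=D,\quad i_m\ge1. $$
\end{Lm}

For an integer $q\ge1$ let $\psi^q$ be the ring endomorphism of $\hat\Lambda$
which multiplies the component of degree $j$ by $q^j$. Put
$$ \xi=\sum_{j\ge1}N_j/j!, $$
and let $\KK\subset\hat\Lambda$ be the subring generated over $\ZZ$ by the
elements $\psi^q\xi$, $q\ge1$. It is stable under all $\psi^q$. The value of
$\psi^q\xi$ on $T$ is the Chern character of $\psi^q(T)-n$. Therefore the value
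on $T$ of any element of $\KK$ is the Chern character of an element of
$K_{S^1}(M)$. We denote by $\td\in\hat\Lambda$ the Todd class.

\subsection{Equivariant Chern numbers}

Write $H^*_{S^1}(\mathrm{pt};\ZZ)=\ZZ[u]$. For $f\in\Lambda$ homogeneous of degree
$j$ define $I(f)\in\QQ$ by the equivariant integral
$$ \int_M f(T)=I(f)\,u^{j-n}, $$
and extend $I$ linearly to $\Lambda$. The functional $I$ vanishes in degrees less
than $n$. Its values on monomials in the $c_i$ are integers, called the
\emph{equivariant Chern numbers}.

\begin{Def}\label{def:D}
If $I\ne0$, let $D$ be the least degree in which $I$ is non-zero, and let $\delta$
be the greatest common divisor of the equivariant Chern numbers of degree $D$.
\end{Def}

Thus $D\ge n$. If $M$ has a non-zero Chern number, then $D=n$ and $\delta$ is the
greatest common divisor of the ordinary Chern numbers.

\subsection{Localization and the index theorem}

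The main theorem uses only two facts about the action.

\begin{Th}[Borel's localization theorem, see \cite{AB}]\label{th:loc}
Every element of the kernel of $H^*_{S^1}(M;\QQ)\to H^*(F;\QQ)[u]$ is killed by
a power of $u$. In particular, its integral over $M$ is zero.
\end{Th}

\begin{Th}[Equivariant Riemann--Roch, see \cite{AS,GGK}]\label{th:rr}
For $x\in K_{S^1}(M)$ there is a Laurent polynomial $\ind(x)\in\ZZ[t,t^{-1}]$ such
that
$$ \ind(x)|_{t=e^u}=\int_M\ch(x)\td(T)\quad\text{in }\QQ[[u]]. $$
\end{Th}

When $F$ is finite we will also use the formulas
\begin{equation}\label{eq:fixed}
I(f)=\sum_{x\in F}\varepsilon_x\frac{f(w_x)}{\prod_{w\in w_x}w},
\qquad
\chi_y(M)=\sum_{x\in F}\varepsilon_x(-y)^{n_x}.
\end{equation}
Here $f(w_x)$ is obtained by substituting the weights for the Chern roots, and
$n_x$ is the number of negative weights at $x$; see \cite[Chapter 9]{BP}. The
genus $\chi_y$ is the Hirzebruch genus with characteristic series
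\begin{equation}\label{eq:chi}
Q_y(X)=\frac{(1+y)X}{1-e^{-(1+y)X}}-yX.
\end{equation}

\subsection{Statement of the main theorem}

Put $e_2=2$, and $e_p=1$ for odd $p$.

\begin{Th}\label{th:main}
Assume that $I\ne0$.
\begin{enumerate}[i)]
\item\label{it:general} For every prime $p$ and every integer $\rho\ge1$,
$$ v_p(\delta)\ \ge\ \frac{1-2p^{-\rho}}{p-1}\,D-2(\rho+e_p)(b-1). $$
\item\label{it:special} In particular, $v_p(\delta)\ge D/p-8(b-1)$ for every $p$,
and $v_2(\delta)\ge 3D/4-10(b-1)$.
\item\label{it:global} We have $D\le225\,(b-1)\,\delta^{1/D}$.
\end{enumerate}
\end{Th}

\section{The numerical Chern ring and its filtration}\label{sec:ring}

In this section and the next we assume that $I\neq0$. We attach to $M$ a graded
ring of dimension at most $b$ and a subgroup in each of its degrees. We then
estimate the effect of multiplication by $N_i/i!$ on these subgroups.

\subsection{The ring $P$}

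Call a homogeneous element $f\in\Lambda$ of degree $j$ \emph{numerically trivial}
if $I(fg)=0$ for all $g$ homogeneous of degree $D-j$. This condition is empty
for $j>D$. The numerically trivial elements span a homogeneous ideal.

\begin{Def}
Let $P=\bigoplus_{j=0}^D P_j$ be the quotient of $\Lambda$ by this ideal, and put
$$ S=\{\,j\mid P_j\ne0\,\}. $$
\end{Def}

The ring $P$ is also a quotient of $\hat\Lambda$, and the operations $\psi^q$ act
on it. The functional $I$ identifies $P_D$ with $\QQ$. The set $S$ contains $0$
and $D$.

\begin{Prop}\label{prop:rank}
We have $|S|\le\dim_\QQ P\le b$. In particular, $b\ge2$.
\end{Prop}

\begin{proof}
Let $r\colon\Lambda\to H^{\mathrm{ev}}(F;\QQ)$ be the ring homomorphism which
evaluates a class on $T$, restricts it to $F$ and sets $u=1$.

We first check that $I$ vanishes on the kernel of $r$. Let $f=f_0+\cdots+f_j$
satisfy $r(f)=0$. The class $\sum_i u^{j-i}f_i(T)$ is homogeneous, and its
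restriction to $F$ vanishes at $u=1$. Hence this restriction is zero. By
Theorem \ref{th:loc} the integral of the class, which is $I(f)u^{j-n}$, is zero.

Now choose homogeneous elements of $\Lambda$ whose classes form a basis of $P$,
and let $f$ be a non-trivial linear combination of them. Its highest component
$f_j$ is not numerically trivial, so $I(f_jg)\ne0$ for some $g$ of degree $D-j$.
As $I$ vanishes in degrees less than $D$, we get $I(fg)=I(f_jg)\ne0$. It follows
that $r(fg)\ne0$, and so $r(f)\neq0$. The chosen elements therefore have linearly
independent images under $r$.
\end{proof}

\subsection{Leading terms of K-theory classes}

Let $\bar\KK$ be the image of $\KK$ in $P$. It is a subring, stable under the
operations $\psi^q$.

\begin{Def}
For $0\le a\le D$ let $G_a\subset P_a$ be the subgroup
$$ G_a=\{\,y_a\mid y\in\bar\KK,\ \ y_j=0\text{ for all }j<a\,\}. $$
\end{Def}

\begin{Prop}\label{prop:integral}
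We have $1\in G_0$ and $I(G_D)\subset\ZZ$.
\end{Prop}

\begin{proof}
The first claim is clear. Let $x\in\KK$. By Theorem \ref{th:rr} there is
$L\in\ZZ[t,t^{-1}]$ with
$$ L(e^u)=\sum_{j\ge D}I\big((x\cdot\td)_j\big)\,u^{j-n}. $$
Thus $L$ vanishes to order at least $D-n$ at $t=1$, and $L=(t-1)^{D-n}L_1$ with
$L_1\in\ZZ[t,t^{-1}]$. Comparing the coefficients of $u^{D-n}$ we obtain
$$ I\big((x\cdot\td)_D\big)=L_1(1)\in\ZZ. $$
If the components of $x$ of degree less than $D$ are numerically trivial, then
the left-hand side equals $I(x_D)$.
\end{proof}

\subsection{Multiplication by a component of the Chern character}

The next lemma is the main step. Its factor $E$ involves only those elements of
$S$ which lie between $a$ and $a+i$.

\begin{Lm}\label{lm:step}
Let $q\ge2$, $a\ge0$ and $i\ge1$ be integers with $a+i\le D$. Put
$$ J=\{\,j\mid 0<j<i,\ a+j\in S\,\},\qquad
E=\prod_{j\in J}(q^i-q^{i-j})(q^{a+i}-q^{a+j}). $$
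Then
$$ E\cdot\frac{N_i}{i!}\cdot G_a\ \subset\ G_{a+i}. $$
\end{Lm}

\begin{proof}
Consider the element
$$ \eta=\Big(\prod_{j\in J}(\psi^q-q^{i-j})\Big)\xi\ \in\ \bar\KK. $$
Its components satisfy
$$ \eta_0=0,\qquad \eta_{i-j}=0\ \text{ for }j\in J,\qquad
\eta_i=\prod_{j\in J}(q^i-q^{i-j})\cdot\frac{N_i}{i!}. $$

Let $y\in\bar\KK$ have no components of degree less than $a$, and put $z=y\eta$.
Then $z$ has no components of degree at most $a$, and
$$ z_{a+i}=\sum_{j=0}^{i}y_{a+j}\,\eta_{i-j}. $$
The term with $j=i$ vanishes because $\eta_0=0$. If $0<j<i$, then either $j\in J$
and $\eta_{i-j}=0$, or $a+j\notin S$ and $y_{a+j}=0$. Hence $z_{a+i}=y_a\eta_i$.

The components of $z$ of degree less than $a+i$ can be non-zero only in the
degrees $a+j$, $j\in J$. Therefore the element
$$ \Big(\prod_{j\in J}(\psi^q-q^{a+j})\Big)z\ \in\ \bar\KK $$
has no components of degree less than $a+i$. Its component of degree $a+i$ is
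$E\,y_aN_i/i!$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We estimate the valuation of the factor $E$, apply Lemma \ref{lm:step} along a
monomial, and finally combine the estimates for different primes.

Fix $p$ and $\rho$. Take $q=3$ if $p=2$, and let $q\ge2$ be a primitive root
modulo $p^2$ if $p$ is odd. Then $q$ is prime to $p$ and
\begin{equation}\label{eq:lte}
v_p(q^j-1)\le e_p+v_p(j)\qquad\text{for all }j\ge1.
\end{equation}
Put $\kappa=(1-2p^{-\rho})/(p-1)$.

\subsection{The cost of one step}

\begin{Lm}\label{lm:cost}
In the notation of Lemma \ref{lm:step},
$$ v_p\big((i-1)!\big)-v_p(E)-1\ \ge\ \kappa\, i-2(\rho+e_p)(|J|+1). $$
\end{Lm}

\begin{proof}
Write $v_p((i-1)!)=A+B$, where
$$ A=\sum_{r=1}^{\rho}\Big\lfloor\frac{i-1}{p^r}\Big\rfloor,\qquad
B=\sum_{r>\rho}\Big\lfloor\frac{i-1}{p^r}\Big\rfloor. $$
For every subset $J'\subset\{1,\ldots,i-1\}$ we have
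$$ \sum_{j\in J'}v_p(j)=\sum_{r\ge1}\#\{j\in J'\mid p^r\text{ divides }j\}
\ \le\ \rho|J'|+B. $$
Up to a power of $q$, the number $E$ equals
$\prod_{j\in J}(q^j-1)(q^{i-j}-1)$. We apply \eqref{eq:lte} and the last
inequality to the sets $J$ and $i-J$. This gives
$$ v_p(E)\le 2(\rho+e_p)|J|+2B. $$
Since $i/p^r-1\le\lfloor(i-1)/p^r\rfloor\le i/p^r$, we also have
$$ A\ge i\,\frac{1-p^{-\rho}}{p-1}-\rho,\qquad B\le i\,\frac{p^{-\rho}}{p-1}, $$
so that $A-B\ge\kappa i-\rho$. Hence the left-hand side in the lemma is at least
$$ \kappa i-(\rho+1)-2(\rho+e_p)|J|. $$
It remains to note that $\rho+1\le2(\rho+e_p)$.
\end{proof}

\subsection{Divisibility at one prime}

By Lemma \ref{lm:newton}, to prove \ref{it:general}) it suffices to bound from
below the valuation of each non-zero number
$$ C=\frac{I(N_{i_1}\cdots N_{i_\ell})}{\ell!\;i_1\cdots i_\ell},
\qquad i_1+\cdots+i_\ell=D. $$
Put $a_0=0$ and $a_m=i_1+\cdots+i_m$. As $C\ne0$, none of the partial products
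$N_{i_1}\cdots N_{i_m}$ is numerically trivial. Thus every $a_m$ belongs to $S$.

Let $J_m$ and $E_m$ be the set and the number of Lemma \ref{lm:step} for
$a=a_{m-1}$ and $i=i_m$. Then $|J_m|+1$ is the number of elements of $S$ in the
interval $(a_{m-1},a_m]$. By Proposition \ref{prop:rank},
\begin{equation}\label{eq:count}
\sum_{m=1}^{\ell}(|J_m|+1)=|S|-1\le b-1.
\end{equation}

Start with $1\in G_0$ and apply Lemma \ref{lm:step} successively for
$m=1,\ldots,\ell$. We find that $\prod_m(E_mN_{i_m}/i_m!)$ lies in $G_D$. By
Proposition \ref{prop:integral},
$$ C\cdot\ell!\cdot\prod_{m=1}^{\ell}\frac{E_m}{(i_m-1)!}\ \in\ \ZZ. $$
Using $v_p(\ell!)\le\ell$, Lemma \ref{lm:cost} and \eqref{eq:count}, we obtain
$$ v_p(C)\ \ge\ \sum_{m=1}^{\ell}\Big(v_p\big((i_m-1)!\big)-v_p(E_m)-1\Big)
\ \ge\ \kappa D-2(\rho+e_p)(b-1). $$
This proves \ref{it:general}).

For $\rho=2$ we have $\kappa=(p^2-2)/(p^2(p-1))\ge1/p$ and $2(\rho+e_p)\le8$.
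For $p=2$ and $\rho=3$ we have $\kappa=3/4$ and $2(\rho+e_p)=10$. This proves
\ref{it:special}).

\subsection{Summation over primes}

Put $X=D/(11(b-1))$. If $X<2$, then \ref{it:global}) holds because $\delta\ge1$.
For $X\ge2$ we use the classical estimates of Mertens and Chebyshev
(see \cite{RS}):
$$ \sum_{p\le X}\frac{\log p}{p}\ge\log X-2,\qquad
\sum_{p\le X}\log p\le X\log4. $$
Together with \ref{it:special}) they give
$$ \log\delta\ \ge\ \sum_{p\le X}\Big(\frac Dp-8(b-1)\Big)\log p
\ \ge\ D\Big(\log X-2-\frac{8\log4}{11}\Big)\ \ge\ D(\log X-3.01). $$
Thus $D\le11e^{3.01}(b-1)\delta^{1/D}$. Since $11e^{3.01}<225$, the proof of
Theorem \ref{th:main} is complete. \qed

\begin{Exl}\label{ex:sphere}
Let $n$ be odd. The group $\widetilde{KO}(S^{2n})$ is killed by $2$, so twice the
generator of $\widetilde K(S^{2n})$ is stably trivial as a real bundle. It defines
a unitary structure on $S^{2n}$ with $c_n=\pm2(n-1)!$. For the trivial action we
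get $b=2$, $D=n$ and $\delta=2(n-1)!$. Hence $\delta^{1/D}$ is asymptotic to $n/e$,
and for these manifolds Theorem \ref{th:main}, \ref{it:global}) is sharp up to
the constant.
\end{Exl}

\section{Applications to Kosniowski's conjecture}\label{sec:appl}

In each of the following statements $M$ has a non-zero Chern number, so that
$D=n$. The first two allow an arbitrary fixed set. The third uses the fixed
points once more, to bound $v_2(\delta)$ from above.

\subsection{Manifolds which do not bound}

\begin{Cr}\label{cr:odd}
If $M$ is not the boundary of a compact smooth manifold, then $b\ge1+3n/40$.
This holds in particular if $F$ consists of an odd number of points.
\end{Cr}

\begin{proof}
By Thom's theorem, $M$ has a non-zero Stiefel--Whitney number. The total
Stiefel--Whitney class of $M$ is the reduction of its total Chern class, so some
Chern number is odd. Thus $v_2(\delta)=0$, and Theorem \ref{th:main},
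\ref{it:special}) gives $3n/4\le10(b-1)$.

If $F$ consists of an odd number of points, then the Euler characteristic
$\chi(M)=\chi(F)$ is odd. Hence $M$ is not a boundary.
\end{proof}

\begin{Cr}\label{cr:small}
If some Chern number of $M$ is not divisible by $p^{\nu+1}$, then
$b\ge1+(n/p-\nu)/8$. If some Chern number $c$ satisfies $0<|c|\le B^n$, then
$b\ge1+n/(225B)$.
\end{Cr}

\begin{proof}
In the first case $v_p(\delta)\le\nu$, and in the second $\delta^{1/n}\le B$. Apply
parts \ref{it:special}) and \ref{it:global}) of Theorem \ref{th:main}.
\end{proof}

\subsection{Manifolds with non-zero $\chi_y$-genus}

\begin{Cr}\label{cr:chi}
Suppose that $F$ consists of $k$ points and that the polynomial $\chi_y(M)$ is
non-zero. Then $k\ge1+n/34$.
\end{Cr}

\begin{proof}
Substitute $y=2z-1$ in \eqref{eq:chi}. Since $v_2((j+1)!)\le j$, the series
$$ \frac{1-e^{-2zX}}{2zX}=\sum_{j\ge0}\frac{(-2zX)^j}{(j+1)!} $$
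is a unit of $\ZZ_{(2)}[z][[X]]$. Hence $Q_{2z-1}(X)$ lies in this ring. Every
coefficient of the polynomial $\chi_{2z-1}(M)$ is therefore a $\ZZ_{(2)}$-linear
combination of Chern numbers, and has $2$-adic valuation at least $v_2(\delta)$.

By \eqref{eq:fixed} we have $\chi_{2z-1}(M)=h(1-2z)$, where
$h(v)=\sum_{x\in F}\varepsilon_xv^{n_x}$. The polynomial $h$ is non-zero and has
at most $k$ terms. By the Vandermonde determinant, its order of vanishing $r$ at
$v=1$ is at most $k-1$. The coefficient of $z^r$ in $h(1-2z)$ is a non-zero
integer of absolute value at most
$$ k\,2^r\binom nr\ \le\ k\,8^r(5/4)^n\ \le\ 2^{\,4(k-1)+n/3}. $$
Here we used $\binom nr4^{-r}\le(5/4)^n$, $k\le2^{k-1}$ and $(5/4)^3<2$. By
Theorem \ref{th:main}, \ref{it:special}),
$$ \frac{3n}{4}-10(k-1)\ \le\ v_2(\delta)\ \le\ 4(k-1)+\frac n3. $$
It follows that $n\le\frac{168}{5}(k-1)\le34(k-1)$.
\end{proof}

\appendix

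\section{The remaining case and the Prouhet--Tarry--Escott problem}\label{app}

The Prouhet--Tarry--Escott problem asks for two distinct multisets of $N$
integers with equal power sums in as many initial degrees as possible. The power
sums cannot agree in all degrees up to $N$. A solution for which they agree in all
degrees less than $N$ is called ideal. The classical general constructions reach
only degrees of order $\sqrt N$; see \cite{BI}. We give two implications between
this problem and Kosniowski's conjecture. They are not used in the rest of the
paper.

\subsection{From manifolds to power sums}

\begin{Prop}
Suppose that $F$ consists of $k$ points and that $I\ne0$. Then there are two fixed
points whose multisets of weights are distinct and have equal power sums in all
degrees less than $n/(k-1)$.
\end{Prop}

\begin{proof}
Collect the terms of the first formula in \eqref{eq:fixed} according to the
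multiset of weights, and choose a multiset $w$ whose total coefficient is
non-zero. For every other multiset $w'$ which occurs, let $j(w')$ be the least $j$
with $N_j(w)\ne N_j(w')$. The element
$$ f=\prod_{w'}\big(N_{j(w')}-N_{j(w')}(w')\big) $$
vanishes at every $w'$ and not at $w$, so $I(f)\ne0$. Thus
$\sum_{w'}j(w')\ge n$. This sum has at most $k-1$ terms.
\end{proof}

\subsection{From power sums to fixed point data}

\begin{Def}
A finite list of signs $\varepsilon_x$ and of multisets $w_x$ of $n$ non-zero
integers is \emph{admissible} if
\begin{equation}\label{eq:adm}
\sum_x\varepsilon_x\,\frac{f(t^{w_x})}{\prod_{w\in w_x}(1-t^{-w})}
\ \in\ \ZZ[t,t^{-1}]
\end{equation}
for every symmetric Laurent polynomial $f$ in $n$ variables with integer
coefficients. Here $t^{w_x}$ denotes the multiset of the powers $t^w$, $w\in w_x$.
\end{Def}

\begin{Prop}\label{prop:pte}
Let $\mu\ge1$, and let $A\ne B$ be multisets of $N$ non-zero integers such that
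\begin{enumerate}[i)]
\item their power sums agree in all degrees less than $N-\mu$;
\item their products agree;
\item no prime divides more than $\mu$ members of $A$, or more than $\mu$ members
of $B$.
\end{enumerate}
Then there is an admissible list of $2^{\mu+2}$ pairwise distinct multisets with
$n=N+1$.
\end{Prop}

\begin{proof}
Put $g=2\prod_{a\in A}|a|$. Define signs $\sigma(l)$, $1\le l\le2^\mu$, by
\begin{equation}\label{eq:prouhet}
\sum_l\sigma(l)v^l=v\prod_{j=0}^{\mu-1}\big(1-v^{2^j}\big).
\end{equation}
For each $l$ take the two multisets $A\cup\{gl\}$, $A\cup\{-gl\}$ with sign
$\sigma(l)$, and the two multisets $B\cup\{gl\}$, $B\cup\{-gl\}$ with sign
$-\sigma(l)$. These multisets are pairwise distinct, since $g$ exceeds the
absolute value of every member of $A$ and $B$.

Write $f(z,z_1,\ldots,z_N)=\sum_mz^mf_m(z_1,\ldots,z_N)$, and put
$$ H_m(z)=\frac{z^m}{1-z^{-1}}+\frac{z^{-m}}{1-z}
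=\frac{z^{m+1}-z^{-m}}{z-1}\ \in\ \ZZ[z,z^{-1}]. $$
The sum in \eqref{eq:adm} equals $\sum_mU_m(t)V_m(t)$, where
$$ U_m=\sum_l\sigma(l)H_m(t^{gl}),\qquad
V_m=\frac{f_m(t^A)}{\prod_{a\in A}(1-t^{-a})}
-\frac{f_m(t^B)}{\prod_{a\in B}(1-t^{-a})}. $$
Applying \eqref{eq:prouhet} to each monomial of $H_m$, we see that $U_m$ is
divisible by $(1-t^g)^\mu$.

The poles of $V_m$ in $\mathbb C^\times$ are $g$-th roots of unity. By iii), those
different from $1$ have order at most $\mu$. By ii),
$$ V_m(e^u)=\frac{\Phi(uA)-\Phi(uB)}{u^N\prod_{a\in A}a} $$
for a symmetric power series $\Phi$ in $N$ variables. By i) the numerator
vanishes to order at least $N-\mu$ at $u=0$, so the pole at $t=1$ also has order
at most $\mu$. Thus $U_mV_m$ has no poles in $\mathbb C^\times$. It is a quotient
of an integral Laurent polynomial by a product of cyclotomic polynomials, and
therefore lies in $\ZZ[t,t^{-1}]$.
\end{proof}

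\begin{Rk}
By Hattori's integrality theorem \cite{Hat74}, the admissible lists are exactly the
fixed point data of unitary $S^1$-manifolds with isolated fixed points. A manifold
realizing the list of Proposition \ref{prop:pte} has $I\ne0$ by \eqref{eq:fixed},
so it does not bound equivariantly. Consequently Kosniowski's conjecture implies
that, for each $\mu$, multisets satisfying i)--iii) exist for only finitely many
$N$. We do not know how to prove this.
\end{Rk}

\end{document}
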